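\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1in]{geometry}
\numberwithin{equation}{section}
\newtheorem{mainthm}{Theorem}
\renewcommand{\themainthm}{\Alph{mainthm}}
\newtheorem{maincor}[mainthm]{Corollary}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newcommand{\C}{\mathbb C}
\newcommand{\Z}{\mathbb Z}
\newcommand{\T}{\mathbb T}
\newcommand{\cA}{\mathcal A}
\newcommand{\cD}{\mathcal D}
\newcommand{\cE}{\mathcal E}
\newcommand{\cF}{\mathcal F}
\newcommand{\cH}{\mathcal H}
\newcommand{\cK}{\mathcal K}
\newcommand{\cN}{\mathcal N}
\newcommand{\cP}{\mathcal P}
\newcommand{\cQ}{\mathcal Q}
\newcommand{\Gt}{\widetilde G}
\newcommand{\ovt}{\mathbin{\overline\otimes}}
\newcommand{\Tr}{\operatorname{Tr}}

\begin{document}

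\title[W$^*$-superrigidity of generic graph-wreath products]
{W$^*$-superrigidity of generic right-angled Coxeter groups
and graph-wreath products}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Ioana, Popa and Vaes embedded every nonamenable group in a
W$^*$-superrigid generalized wreath product. Their groups are never finitely
presented. We replace the direct sum in the wreath product by a graph product
over a generic graph, and obtain all the conclusions of their theorem with no
hypothesis on the acting group. Consequently every countable group is a retract
of a W$^*$-superrigid group, which can be taken finitely presented or
torsion-free whenever the given group is. The acting group may be trivial:
almost every right-angled Coxeter group is W$^*$-superrigid, and so are all of
its finite index subgroups. We also determine all groups that have the same von
Neumann algebra as a generic right-angled Artin group.
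\end{abstract}

\maketitle

\section{Introduction}

All groups are countable. We write $u_g$ and $\lambda_s$ for the canonical
unitaries of $LG$ and $L\Lambda$. An icc group $G$ is \emph{W$^*$-superrigid}
if the existence of a $*$-isomorphism $\pi:L\Lambda\to(LG)^t$, for a group
$\Lambda$ and some $t>0$, forces $t=1$ and $\Lambda\cong G$. It is
\emph{strongly W$^*$-superrigid} if moreover every such $\pi$ has the form
\[
\pi(\lambda_s)=\omega(s)\,w\,u_{\delta(s)}\,w^*
\]
for a character $\omega$, an isomorphism $\delta:\Lambda\to G$ and a unitary
$w\in LG$.

\subsection*{Previous results}
The main theorem of Ioana, Popa and Vaes \cite[Theorem 1.1]{IPV} says the
following. Let $\Gamma_0$ be nonamenable, let $S$ be infinite amenable, and put
$I=(\Gamma_0\wr S)/S$. Then $(\Z/n\Z)^{(I)}\rtimes(\Gamma_0\wr S)$ is
W$^*$-superrigid for square-free $n\ge2$, and strongly so for $n=2,3$. These
groups retract onto $\Gamma_0\wr S$, so they are not finitely presented.

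Later examples include left-right wreath products (Berbec--Vaes \cite{BV}),
amalgams, HNN extensions and direct products \cite{CI,CDAD,CD}, and
property~(T) groups (Chifan--Ioana--Osin--Sun \cite{CIOS}). Donvil and Vaes
\cite{DoV} allowed cocycle twists and virtual isomorphisms. All these groups
are built from wreath or wreath-like products. Two recent preprints of OpenAI
\cite{OAI1,OAI2} obtain superrigidity, including twists and finite index
correspondences, for icc groups commensurable with property~(T) lattices over
local fields of characteristic zero. This gives finitely presented examples, but
lattices cannot contain arbitrary finitely presented groups. Property~(T) alone
does not imply W$^*$-superrigidity; see \cite{Zh}.

The known rigidity theorems for graph products \cite{CDD,BCC,DrV,HI} compare two
graph products with diffuse vertex algebras. For instance, Horbez and Ioana
\cite{HI} distinguish transvection-free right-angled Artin groups from one
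another, and they record the case of finite-dimensional vertex algebras as open.
Structural results on graph-wreath product factors are due to Hoshino \cite{Ho}.

\subsection*{New results}
Let $\Gamma$ be a group, possibly trivial, with a finite symmetric generating
set $E\ni1$. Let $Y$ be a finite set, put $V=\Gamma\times Y$ with the left
translation action, and identify $Y$ with $\{1\}\times Y$.

\begin{definition}
A $\Gamma$-invariant simple graph $X$ on $V$ is \emph{generic} if the following
hold.
\begin{itemize}
\item[(G1)] No edge joins two vertices of the same orbit, and all neighbours of
vertices of $Y$ lie in $EY$.
\item[(G2)] If $S\subset EY$ and $S'\subset V$ are disjoint and
$|S|+|S'|\le20$, then some vertex of $Y\setminus(S\cup S')$ is adjacent to every
vertex of $S$ and to no vertex of $S'$.
\end{itemize}
\end{definition}

Generic graphs exist for every $(\Gamma,E)$ by Lemma \ref{exist}. For trivial
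$\Gamma$ they are the finite $20$-existentially closed graphs. These include
almost all finite graphs, and all sufficiently large Paley graphs \cite{BT}.
We have not optimized the number $20$.

Fix a generic $X$ and nontrivial amenable groups $H_a$, $a\in Y$. Put a copy
$W_v$ of $H_a$ at each vertex $v\in\Gamma a$. Let $W$ be the graph product: the
free product of the $W_v$, modulo the relations $[W_v,W_{v'}]=1$ for adjacent
$v,v'$. The group $\Gamma$ acts on $W$ by permuting the copies. With the
complete graph in place of $X$, the group $W\rtimes\Gamma$ would be a wreath
product.

\begin{mainthm}\label{A}
Let $\Gamma_0\le\Gamma$ be any subgroup and put $G=W\rtimes\Gamma_0$. Let
$\Lambda$ be any group and $\pi:L\Lambda\to(LG)^t$ a $*$-isomorphism. Then
$t=1$. There are a unitary $w\in LG$, subgroups $\Lambda_v\le\Lambda$, an
embedding $\delta:\Gamma_0\to\Lambda$ and a character $\omega$ of $\Gamma_0$
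such that
\[
\pi(L\Lambda_v)=w\,L(W_v)\,w^*\quad(v\in V),\qquad
\pi(\lambda_{\delta(\gamma)})=\omega(\gamma)\,wu_\gamma w^*
\quad(\gamma\in\Gamma_0).
\]
The group $\Lambda$ is the semidirect product of the graph product of the
$\Lambda_v$ over $X$ by $\delta(\Gamma_0)$, and
$\delta(\gamma)\Lambda_v\delta(\gamma)^{-1}=\Lambda_{\gamma v}$.

In particular, $G$ is W$^*$-superrigid if all $H_a$ are cyclic of square-free
order, and strongly W$^*$-superrigid if all $H_a$ have order $2$ or $3$.
\end{mainthm}

\begin{mainthm}\label{B}
Suppose that all $H_a$ have order $2$, so that $W$ is a right-angled Coxeter
group. Then every subgroup $G\le W\rtimes\Gamma$ with $[W:W\cap G]<\infty$ is
strongly W$^*$-superrigid.
\end{mainthm}

\begin{maincor}\label{C}\leavevmode
\begin{enumerate}
\item Every countable group $\Gamma_0$ is a retract of a strongly
W$^*$-superrigid group $G$. One can choose $G$ to have all of the following
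properties that $\Gamma_0$ has: finitely generated, finitely presented, of type
$F_k$ $(k\le\infty)$, torsion-free.
\item For a proportion tending to $1$ of the graphs on $n$ vertices, the
right-angled Coxeter group and all of its finite index subgroups are strongly
W$^*$-superrigid.
\item Let $X$ be a finite $20$-existentially closed graph and $A_X$ its
right-angled Artin group. Then $L\Lambda\cong L(A_X)$ if and only if $\Lambda$
is a graph product over $X$ of infinite abelian groups.
\end{enumerate}
\end{maincor}

Theorem \ref{A} has all the conclusions of \cite[Theorem 1.1]{IPV}, for a
different augmentation of $\Gamma_0$. It needs neither nonamenability nor the
auxiliary wreath product with $S$, and the augmentation preserves finite
presentability. To our knowledge, it was not known that every finitely presented
group even embeds in a finitely presented W$^*$-superrigid group. Applying (1)
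to Higman's universal group gives a single finitely presented W$^*$-superrigid
group containing them all. Also to our knowledge, (2) gives the first
W$^*$-superrigid Coxeter groups and the first W$^*$-superrigid fundamental
groups of compact nonpositively curved cube complexes. In contrast with the
earlier results on graph products, nothing is assumed about $\Lambda$.

\subsection*{Method}
An isomorphism gives an $L\Lambda$-$LG$-bimodule $\cE$. For commensurability
classes $\xi$ and $x$ of subgroups of $\Lambda$ and $G$, let $p(\xi,x)$ be the
projection onto the part of $\cE$ where $\xi$ and $x$ are related by finite index
bimodules. On suitable posets of classes, these projections form a \emph{magic
unitary}: every row and every column is a partition of unity. An interval with
exactly two intermediate elements gives a $2\times2$ magic unitary, whose entries
must commute. This produces an atomic abelian algebra on $\cE$, and we show that
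its atoms are the lines $\C\lambda_sw$.

We use Popa's intertwining theory \cite{Po} and the comultiplication method of
\cite{PV1,IPV}. The last step is in the spirit of \cite[Section 3]{IPV}.
Transferring a coupling to a combinatorial object is a strategy from measure
equivalence rigidity \cite{Ki,HH}. The relations satisfied by the $p(\xi,x)$
resemble those of Bichon's quantum automorphism groups of graphs \cite{Bi}.
Apart from standard facts, the analytic input consists of the next two theorems.

\begin{theorem}[{Vaes \cite[Theorem A]{Va}, extending work of Ioana}]\label{vaes}
Let $\cN=\cN_1*_B\cN_2$ be a tracial amalgamated free product, $r\in\cN$ a
nonzero projection, and $P\subset r\cN r$ an amenable von Neumann subalgebra. Let
$R$ be the von Neumann algebra generated by the normalizer of $P$ in $r\cN r$.
Then $P\prec B$, or $R\prec\cN_i$ for some $i$, or $R$ is amenable relative
to $B$.
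\end{theorem}

\begin{theorem}[{Ioana \cite{Io}; Drimbe--Hoff--Ioana \cite[Theorem 4.1]{DHI}}]
\label{dhi}
Let $\Lambda$ be icc and define $\Delta(\lambda_s)=\lambda_s\otimes\lambda_s$.
Let $P,Q\subset L\Lambda$ be von Neumann subalgebras with
$\Delta(P)\prec L\Lambda\ovt Q$. Then there is a decreasing sequence of subgroups
$\Sigma_k\le\Lambda$ such that $P\prec L\Sigma_k$ for all $k$ and
$Q'\cap L\Lambda\prec L\bigl(\bigcup_kC_\Lambda(\Sigma_k)\bigr)$.
\end{theorem}

\section{The groups}

\begin{lemma}\label{exist}
Let $Y=\{1,\dots,n\}$. For $i<j$ and $\gamma\in E$, include the $\Gamma$-orbit
of the edge $\{(1,i),(\gamma,j)\}$ independently with probability $1/2$. The
resulting graph is generic with probability tending to $1$ as $n\to\infty$.
\end{lemma}

\begin{proof}
Condition (G1) always holds, and in (G2) we may therefore assume that
$S'\subset EY$. Given $S,S'$, at least $n-20$ vertices of $Y$ have orbits
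disjoint from $S\cup S'$. The adjacencies between these vertices and $S\cup S'$
are independent. So (G2) fails with probability at most
$(2|E|n+1)^{20}(1-2^{-20})^{n-20}$.
\end{proof}

From now on $X$ is generic, hence locally finite, and $\Gt=W\rtimes\Gamma$. We
fix a subgroup
\[
G\le\Gt\qquad\text{with}\qquad[W:W\cap G]<\infty .
\]
This covers both main theorems.

For $T\subset V$ let $W_T=\langle W_v:v\in T\rangle$. It is the graph product
over $T$ and a retract of $W$, and $W_S\cap W_T=W_{S\cap T}$. Let $T^\perp$ be
the set of vertices adjacent to every vertex of $T$, and put
$\widehat T=T\cup T^\perp$. Comparing presentations gives, for $v\in U\subset V$
and $R=\{v\}^\perp\cap U$,
\begin{equation}\label{split1}
W_U=W_{U\setminus v}*_{W_R}W_{R\cup v}.
\end{equation}
If $U$ is $\Gamma$-invariant, freeness of the action and (G1) give in the same
way
\begin{equation}\label{split2}
W_U\rtimes\Gamma=(W_{U\setminus\Gamma v}\rtimes\Gamma)*_{W_R}W_{R\cup v}.
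\end{equation}

A \emph{parabolic subgroup of type $T$} is a subgroup $hW_Th^{-1}$ with $h\in W$
and $T$ finite. The following facts are standard \cite[Section 3]{AM}. They hold
in every graph product, in particular in each $W_U$.
\begin{itemize}
\item[(P1)] $hW_Th^{-1}\subset W_S$ if and only if $T\subset S$ and
$h\in W_SW_{T^\perp}$.
\item[(P2)] $W_S\cap hW_Th^{-1}=kW_Dk^{-1}$ for some $k\in W_S$ and
$D\subset S\cap T$.
\end{itemize}
Thus strictly nested parabolic subgroups have strictly nested types. For finite
$T\neq\emptyset$, the normalizer of $W_T$ in $\Gt$ is
$W_{\widehat T}\rtimes\operatorname{Stab}_\Gamma(T)$. This stabilizer is finite,
and it is trivial if $T\subset Y$.

Call $T$ \emph{cone-free} if each vertex of $T$ is nonadjacent to some other
vertex of $T$.
\begin{itemize}
\item[(P3)] If $T$ is finite and cone-free, a parabolic subgroup that contains a
finite index subgroup of $W_T$ contains $W_T$. In particular, the commensurator
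of $W_T$ in $\Gt$ is its normalizer.
\end{itemize}
By (P2) it suffices to see that $[W_T:W_D]=\infty$ for $D\subsetneq T$. Take
$a\in T\setminus D$ and $b\in T\setminus a$ nonadjacent to $a$. The retraction
onto $W_a*W_b$ maps $W_D$ into $W_b$, which has infinite index.

We write $[K]$ for the commensurability class of a subgroup $K$. Classes are
ordered by virtual inclusion, and $[K]\wedge[K']=[K\cap K']$. We abbreviate
$[W_T]$ to $[T]$, and $[gKg^{-1}]$ to $g[K]$. Every parabolic subgroup meets $G$
in a subgroup of finite index, so we also regard its class as a class of
subgroups of $G$.

If $W_T$ is nonamenable, then $T$ has a subset $A$ with $|A|\le3$ such that $W_A$
is a nonamenable free product. Indeed, either some $a\in T$ has two
non-neighbours $b,c\in T$ and we use $W_a*W_{\{b,c\}}$, or $W_T$ is a direct sum
of vertex groups and free products of two vertex groups. A \emph{seed} is a set
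$A$ that is minimal with $W_A$ nonamenable and satisfies $A^\perp\ne\emptyset$.
So a seed is cone-free, has at most three vertices, and has a translate contained
in $EY$; and $W_A$ is icc. Put
\[
\cP_1=\{g[A^\perp]:g\in\Gt,\ A\text{ a seed}\},\qquad
\cP=\{x_1\wedge\dots\wedge x_m:m\ge1,\ x_i\in\cP_1\}.
\]
By (P2), the elements of $\cP$ are classes of parabolic subgroups. A
\emph{non-edge} is a set of two distinct nonadjacent vertices.

\begin{lemma}\label{comb}\leavevmode
\begin{enumerate}
\item[(a)] Distinct elements of $\cP_1$ are incomparable.
\item[(b)] If $S\subset EY$ and $|S|\le17$, then
$S=\bigcap A^\perp=\bigcap\widehat A$, where $A$ runs over the seeds contained in
$Y\cap S^\perp$. In particular $[S]\in\cP$.
\item[(c)] Let $B\subset EY$ and $|B|\le3$. If $g\in\Gt$ fixes $[S]$ for all
non-edges $S\subset Y\cap B^\perp$, then $g\in W_B$.
\item[(d)] If $A$ is a seed, then $W_{A^\perp}$ is icc and every finite index
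subgroup of $W_{\widehat A}$ has trivial centralizer in $\Gt$. In particular $G$
is icc.
\item[(e)] $\Gamma\cap g\Gamma g^{-1}$ is finite for all
$g\in\Gt\setminus\Gamma$.
\end{enumerate}
\end{lemma}

\begin{proof}
(a) Let $A$ be a seed and $v\notin A$. By (G2), $A^\perp$ contains a vertex
distinct from and nonadjacent to $v$. Hence $A^{\perp\perp}=A$ and $A^\perp$ is
cone-free. Suppose that $[A^\perp]\le h[B^\perp]$ with $h\in W$ and $B$ a seed.
By (P3), $W_{A^\perp}\subset hW_{B^\perp}h^{-1}$. By (P1),
$B\subset A^{\perp\perp}=A$. So $B=A$ and the inclusion is an equality.

(b) Let $v\notin S$. Three applications of (G2) give three pairwise nonadjacent
vertices of $Y\cap S^\perp$, all distinct from and nonadjacent to $v$. They
contain a seed $A$, and $v\notin\widehat A$.

(c) By (P3), $g\in W_{\widehat S}$ for all these $S$. By (G2), the intersection
of the sets $\widehat S$ is $B$.

(d) We may assume that $A\subset EY$. By (c), an element that centralizes a
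finite index subgroup of $W_{A^\perp}$ lies in $W_A$. Now use that
$W_A\cap W_{A^\perp}=\{1\}$ and that $W_A$ is icc.

(e) We may assume that $g\in W\setminus\{1\}$. Elements of the intersection
commute with $g$, so they preserve the finite nonempty set of vertices that occur
in a reduced word for $g$.
\end{proof}

\section{Intertwining projections}

A \emph{$(\Xi,\Pi)$-bimodule} is a Hilbert $L\Xi$-$L\Pi$-bimodule $\cH$. We view
it as a unitary representation of $\Xi\times\Pi$. Subspaces are always closed.
A subspace invariant under a subgroup $K$ is \emph{finite over $K$} if it is
spanned by finitely many $K$-orbits. It then has finite $LK$-dimension.

For $\Sigma\le\Xi$ and $K\le\Pi$, let
\[
e(\Sigma\prec K)\in B(\cH)
\]
be the projection onto the closed span of the $\Sigma\times K$-invariant subspaces
that are finite over $K$. Its range contains every $\Sigma\times K$-invariant
subspace of finite $LK$-dimension, as one sees by cutting with central
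projections of $LK$.

Assume that $\cH$ is finite over $\Pi$. Then $\cH=p_0(\C^n\otimes\ell^2\Pi)$ for
a projection $p_0\in M_n(L\Pi)$, and $L\Xi$ acts through a normal homomorphism
into $p_0M_n(L\Pi)p_0$. The condition $e(\Sigma\prec K)\ne0$ is Popa's relation
$\prec$ between the image of $L\Sigma$ and $LK$ \cite{Po}.

The vectors in $p_0(\C^n\otimes L\Pi)$ are called \emph{bounded}. A
\emph{$(\Sigma,K)$-intertwiner} is a row $\alpha=(\alpha_1,\dots,\alpha_k)$ of
bounded vectors such that $b\alpha=\alpha\varphi(b)$ for all $b\in L\Sigma$, where
$\varphi:L\Sigma\to M_k(LK)$ is a possibly nonunital $*$-homomorphism. As usual,
\begin{equation}\label{dense}
e(\Sigma\prec K)\cH=\overline{\operatorname{span}}\,
\{\alpha_i\,LK:\alpha\text{ a $(\Sigma,K)$-intertwiner}\}.
\end{equation}
Indeed, a Pimsner--Popa basis of an invariant subspace that is finite over $K$ is
a row $\eta$ with $b\eta=\eta\varphi(b)$. The spectral projections of $\eta\eta^*$
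commute with $\Sigma$, and cutting by them approximates $\eta$ by intertwiners.

Part (b) of the next lemma is an exact form of a familiar intersection
principle; compare \cite{HPV}.

\begin{lemma}\label{calc}
Let $\cH$ be finite over $\Pi$.
\begin{enumerate}
\item[(a)] The projection $e(\Sigma\prec K)$ is central in the commutant of
$\Sigma\times K$, and it restricts to the corresponding projection on each
$\Sigma\times K$-invariant subspace. It is decreasing in $\Sigma$, increasing in
$K$, and depends only on $[\Sigma]$ and $[K]$. Its conjugate by
$(s,g)\in\Xi\times\Pi$ is $e(s\Sigma s^{-1}\prec gKg^{-1})$.
\item[(b)] $e(\Sigma\prec K_1)\,e(\Sigma\prec K_2)=e(\Sigma\prec K_1\cap K_2)$.
\item[(c)] Let $r$ be a projection commuting with $\Sigma\times K$. If $r$ is
orthogonal to $grg^{-1}$ for all $g\in\Pi\setminus K$, then
$r\le e(\Sigma\prec K)$.
\end{enumerate}
\end{lemma}

\begin{proof}
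(a) An operator commuting with $\Sigma\times K$ maps each subspace in the
definition into another one. This gives the first sentence. Let $\cK$ be such a
subspace. If $K\le K'$, the $K'$-span of $\cK$ is finite over $K'$. The space
$\cK$ is finite over every finite index subgroup of $K$. If $\Sigma$ has finite
index in $\Sigma'$, the $\Sigma'$-span of $\cK$ is finite over $K$. The remaining
assertions are immediate.

(b) Put $K_0=K_1\cap K_2$ and $e_i=e(\Sigma\prec K_i)$. Let $\chi_i$ be the
projection of $\ell^2\Pi$ onto $\ell^2K_i$. Let $\Tr$ be the canonical trace on
the commutant of the right $K_0$-action. For $b\in L\Pi$ we have
\[
\|\chi_1b\chi_2\|_{2,\Tr}^2=\sum_{g\in K_2/K_0}\|\chi_1b\,\delta_g\|^2
\le\|b\|_2^2,
\]
because the cosets $K_1g^{-1}$, $g\in K_2/K_0$, are disjoint.

Let $\alpha$ be a $(\Sigma,K_1)$-intertwiner and $\beta$ a
$(\Sigma,K_2)$-intertwiner. The operators $T_1=\sum\alpha_i\chi_1\alpha_i^*$ and
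$T_2=\sum\beta_j\chi_2\beta_j^*$ commute with $\Sigma\times K_0$, and
$\|T_1T_2\|_{2,\Tr}<\infty$ by the estimate. So the spectral subspaces of
$|T_1T_2|$ away from $0$ have finite $LK_0$-dimension. Using centrality of $e_0$,
we get
\[
T_1(1-e_0)T_2=T_1T_2(1-e_0)=0.
\]
By \eqref{dense}, the supports of the operators $T_i$ have supremum $e_i$. Hence
$e_1(1-e_0)e_2=0$. Since $e_0\le e_1,e_2$, this says that $e_1e_2=e_0$.

(c) The $\Pi$-span of $r\cH$ is the module induced from $r\cH$. Therefore
$\dim_{LK}r\cH\le\dim_{L\Pi}\cH<\infty$.
\end{proof}

\section{Locating commuting subgroups}

In this section $\Xi$ is generated by commuting subgroups $\Sigma$ and $C$, with
$C$ nonamenable, and $\Pi$ is any group. For a group $K$, call a
$(\Xi,\Pi\times K)$-bimodule \emph{admissible over $K$} if it is nonzero, it is
finite over $\Pi\times K$, and the representation of $C\times\Pi$ on it is
contained in a multiple of the regular representation. For $K'\le K$ we
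abbreviate
\[
e(K')=e(\Sigma\prec\Pi\times K').
\]
These projections commute with $\Xi$, since $\Xi$ normalizes $\Sigma$.

The next lemma combines a known use of Theorem \ref{vaes} (see
\cite[Section 2]{CD}) with an intersection argument for relative amenability
(compare \cite{PV2,BCC}).

\begin{lemma}\label{afp}
Let $\cH$ be admissible over $K$. Suppose that $K=K_i'*_{K_i}K_i''$ for
$1\le i\le m$, and that all intersections $\bigcap_ig_iK_ig_i^{-1}$ with
$g_i\in K$ are amenable. For $m=0$ this means that $K$ is amenable. Then $m\ge1$,
and $e(K_i')\ne0$ or $e(K_i'')\neq0$ for some $i$.
\end{lemma}

\begin{proof}
Suppose not. Write $\cH=p_0(\C^n\otimes\ell^2(\Pi\times K))$, and put
$N=M_n(L\Pi)$ and $\cN=N\ovt LK$. Let $P,Q\subset p_0\cN p_0$ be the images of
$L\Sigma$ and $LC$. Fix $i$. The algebra $P$ intertwines into neither
$N\ovt LK_i'$ nor $N\ovt LK_i''$. By \cite[Corollary F.14]{BO}, it has an abelian
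subalgebra with the same property. The normalizer of that subalgebra contains
the unitaries of $Q$. By Theorem \ref{vaes}, $Q$ is amenable relative to
$N\ovt LK_i$.

For a $K$-set $I$, let $\cH(I)=L^2\cN\otimes\ell^2I$ be the usual
$\cN$-bimodule, on which $K$ acts diagonally from the left. We have
\[
\cH(K/K_i)\cong L^2\cN\otimes_{N\ovt LK_i}L^2\cN,\qquad
\cH(I)\otimes_\cN\cH(J)\cong\cH(I\times J).
\]
Relative amenability says that $p_0L^2\cN$ is weakly contained in $p_0\cH(K/K_i)$
as a $Q$-$\cN$-bimodule \cite[Proposition 2.4]{PV2}. Tensoring on the right and
using induction, $p_0L^2\cN$ is weakly contained in $p_0\cH(\prod_iK/K_i)$. The
action on this product has amenable stabilizers. So $p_0L^2\cN$ is weakly
contained in
\[
p_0\cH(K)=p_0L^2\cN\otimes_NL^2\cN.
\]
By admissibility, the latter is contained in a multiple of the coarse
$LC$-$\cN$-bimodule. Hence the conjugation representation of $C$ on
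$p_0L^2\cN p_0$ is weakly contained in the regular representation. It fixes the
vector $p_0$, so $C$ is amenable, a contradiction.
\end{proof}

\begin{proposition}\label{locate}
Let $\cH$ be admissible over $G$. Then $e(G\cap gKg^{-1})\ne0$ for some
$g\in\Gt$, where either $K=\Gamma$ or $K=W_{A^\perp}$ for a seed $A$.
\end{proposition}

\begin{proof}
The bimodule induced from $\Pi\times G$ to $\Pi\times\Gt$ is admissible over
$\Gt$. It is spanned by the $\Gt$-translates of $\cH$, and $e(G)$ is the identity
on $\cH$. If $e(K)\ne0$ in the induced bimodule, then some $e(gKg^{-1})$ is
nonzero on $\cH$, and so is $e(G\cap gKg^{-1})$ by Lemma \ref{calc}(b). We may
therefore assume that $G=\Gt$. We also assume that $e(\Gamma)=0$.

\emph{Step 1: $e(W_T)\ne0$ for some finite $T$.}
Suppose not. Choose a minimal $\Gamma$-invariant $U\subset V$ such that
$e(\Xi\prec\Pi\times K)\ne0$ for $K=W_U\rtimes\Gamma$. Then $U\ne\emptyset$, and
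$\cH$ has a subspace that is admissible over $K$. Consider the splittings
\eqref{split2} for $v\in U\cap Y$. By (G1), the type of any conjugate of the edge
group for $v$ is disjoint from $\Gamma v$. So all the intersections in
Lemma \ref{afp} are trivial. That lemma gives $v$ with $e(K')\ne0$ on the
subspace, where $K'=W_{U\setminus\Gamma v}\rtimes\Gamma$.

For $k\in K\setminus K'$, the group $K'\cap kK'k^{-1}$ lies in a conjugate of the
edge group, which is parabolic. Hence $e(K')e(kK'k^{-1})=0$. Applying
Lemma \ref{calc}(c) in the subspace gives $e(\Xi\prec\Pi\times K')\ne0$. This
contradicts the minimality of $U$.

\emph{Step 2.}
Choose $T$ of minimal cardinality with $r=e(W_T)\ne0$. Then $T\ne\emptyset$,
because $e(\Gamma)=0$. If $g$ does not normalize $W_T$, then $W_T\cap gW_Tg^{-1}$
has smaller type, so $r$ is orthogonal to $grg^{-1}$. By Lemma \ref{calc}(a),(c),
\[
r\le e(\Xi\prec\Pi\times W_{\widehat T}).
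\]
So $r\cH$ has a subspace $\cH_1$ that is admissible over $W_{\widehat T}$. By
Lemma \ref{calc}(b) and minimality, $e(W_S)$ vanishes on $\cH_1$ whenever
$T\not\subset S$.

Let $T_0$ be the set of vertices of $T$ that are nonadjacent to some other vertex
of $T$. For $v\in T_0$, consider the splitting \eqref{split1} of $W_{\widehat T}$.
Both of its factors have the form $W_S$ with $T\not\subset S$. Any intersection of
conjugates of the edge groups, one for each $v\in T_0$, is conjugate into
\[
W_{\widehat T\setminus T_0}=W_{T^\perp}\times\prod_{a\in T\setminus T_0}W_a .
\]
By Lemma \ref{afp} applied to $\cH_1$, this group is nonamenable. Hence $T^\perp$
contains a seed $A$. Then $T\subset A^\perp$ and $e(W_{A^\perp})\ne0$.
\end{proof}

\section{The magic unitary}

Fix an isomorphism $L\Lambda\cong(LG)^t$; then $\Lambda$ is icc. Put $M=LG$ and
identify $L\Lambda=p_0M_n(M)p_0$, where $(\Tr\otimes\tau)(p_0)=t$. Consider the
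$(\Lambda,G)$-bimodule
\[
\cE=p_0(\C^n\otimes\ell^2G).
\]
It is finite over both groups, the two actions generate each other's commutants,
and the bounded vectors are the same for both actions. Exchanging the two sides,
we also have projections $e(K\prec\Sigma)$ for $K\le G$ and $\Sigma\le\Lambda$.
For classes $\xi$ of subgroups of $\Lambda$ and $x$ of subgroups of $G$, put
\[
p(\xi,x)=e(\xi\prec x)\,e(x\prec\xi).
\]
By Lemma \ref{calc}(a) this is a projection, and its conjugate by
$(s,g)\in\Lambda\times G$ is $p(s\xi,gx)$.

\begin{lemma}\label{trans}
If $e(\xi\prec x)\,e(x\prec\eta)\ne0$, then $\xi\le\eta$. Symmetrically, if
$e(x\prec\xi)\,e(\xi\prec y)\ne0$, then $x\le y$.
\end{lemma}

\begin{proof}
Let $\xi=[\Sigma]$, $\eta=[\Sigma']$ and $x=[K]$. By \eqref{dense} there are
finite families of bounded vectors $(\alpha_i)$ and $(\beta_j)$ with
\[
L\Sigma\,\alpha_i\subset\sum_k\alpha_k\,LK,\qquad
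\beta_j\,LK\subset\sum_kL\Sigma'\,\beta_k,
\]
and nonorthogonal vectors $a\in\sum_i\alpha_iLK$ and
$b\in\sum_jL\Sigma'\beta_j$. The closure of
$\sum_{i,j}\alpha_i\beta_j^*L\Sigma'$ in $\ell^2\Lambda$ contains every
$\alpha_i\,LK\,\beta_j^*$. It is therefore $\Sigma$-invariant and contains
$ab^*$. Let $r$ be the projection onto it. Since $\tau(ab^*)\ne0$, we have
$r\delta_1\ne0$. Moreover
\[
[\Sigma:\Sigma\cap\Sigma']\,\|r\delta_1\|^2
\le\sum_{s\in\Lambda/\Sigma'}\|r\delta_s\|^2
=\dim_{L\Sigma'}(r\,\ell^2\Lambda)<\infty.\qedhere
\]
\end{proof}

\begin{lemma}\label{rules}
The following hold for all classes $\xi,\eta,x,y$.
\begin{enumerate}
\item[(M1)] If $p(\xi,x)p(\eta,y)\ne0$, then $\xi\le\eta$ if and only if
$x\le y$. In particular, $\xi=\eta$ if and only if $x=y$.
\item[(M2)] If $x\le y$ or $\xi\le\eta$, then $p(\xi,x)$ and $p(\eta,y)$ commute.
\item[(M3)]
$p(\xi,x)p(\eta,y)=p(\xi\wedge\eta,x\wedge y)\,p(\xi,x)p(\eta,y)$.
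\end{enumerate}
\end{lemma}

\begin{proof}
(M1) If $x\le y$, then $p(\xi,x)\le e(\xi\prec y)$ and
$p(\eta,y)\le e(y\prec\eta)$, so Lemma \ref{trans} applies. The converse is
symmetric.

(M2) Either the product is zero, or both inequalities hold. In the second case
$p(\eta,y)$ commutes with suitable representatives of $\xi$ and $x$, and we use
the centrality in Lemma \ref{calc}(a).

(M3) Put $\zeta=\xi\wedge\eta$. We have $p(\xi,x)\le e(\zeta\prec x)$ and
$p(\eta,y)\le e(\zeta\prec y)$. By Lemma \ref{calc}(b), inserting
$e(\zeta\prec x\wedge y)$ between $p(\xi,x)$ and $p(\eta,y)$ does not change the
product. By centrality the inserted projection commutes with both. The same
argument applies to $e(x\wedge y\prec\zeta)$.
\end{proof}

To see that enough of these projections are nonzero, we use the
$(G,\Lambda\times G)$-bimodule
\[
\cD=\overline\cE\otimes\cE .
\]
The two copies of $G$ act on the two legs, and $\Lambda$ acts diagonally. By Fell
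absorption, the restrictions to $G\times\Lambda$ and to $\Lambda\times G$ are
contained in multiples of the regular representations.

Suppose that $\cK_1\subset\cE$ is spanned by the $\Sigma$-orbits of finitely many
vectors $\alpha_i$. Suppose that $\cK_2\subset\cE$ is $\Sigma$-invariant and is
spanned by the $K'$-orbits of finitely many vectors $\beta_j$. Then
$\overline{\cK_1}\otimes\cK_2$ is spanned by the $\Sigma\times K'$-orbits of the
vectors $\overline{\alpha_i}\otimes\beta_j$. Thus $\cD$ is finite over
$\Lambda\times G$. Writing $e_\cD$ for its intertwining projections, we also
obtain, for $K,K'\le G$ and $\Sigma\le\Lambda$,
\begin{equation}\label{aug}
e(K\prec\Sigma)\ne0\ \text{ and }\ e(\Sigma\prec K')\ne0
\quad\Longrightarrow\quad e_\cD(K\prec\Lambda\times K')\ne0 .
\end{equation}
This is a bimodule form of a lemma from \cite{CDAD,CD}.

\begin{lemma}\label{exclude}
Let $\Gamma'=G\cap g_0\Gamma g_0^{-1}$ with $g_0\in\Gt$. Then
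$e_\cD(x\prec\Lambda\times\Gamma')=0$ for all $x\in\cP_1$.
\end{lemma}

\begin{proof}
For infinite $K\le G$ put $f(K)=e_\cD(K\prec\Lambda\times\Gamma')$. A nonzero
$K\times\Lambda$-invariant subspace of $\cD$ has positive
$L(K\times\Lambda)$-dimension, hence infinite $L\Lambda$-dimension. So
$e_\cD(K\prec\Lambda\times\{1\})=0$. By Lemmas \ref{comb}(e) and \ref{calc}(b),
the conjugates of $f(K)$ under the second copy of $G$, indexed by $G/\Gamma'$,
are mutually orthogonal. If an infinite subgroup $K'$ commutes with $K$, then it
commutes with $f(K)$, and Lemma \ref{calc}(c) gives $f(K)\le f(K')$. By symmetry
$f(K)=f(K')$.

By (G2), for any two non-edges $S,S'\subset EY$ there is a non-edge in
$Y\cap(S\cup S')^\perp$. So for $g\in\Gt$, the projection $f_g=f(g[S])$ does not
depend on the non-edge $S\subset EY$. Taking $S\subset Y$ shows that
$f_{g\gamma}=f_g$ for $\gamma\in E$. Taking $S\ni v$ shows that $f_{gh}=f_g$ for
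$h\in W_v$ and $v\in Y$. Hence $f=f_g$ does not depend on $g$, and $f$ commutes
with the first copy of $G$.

Thus $f\in\overline{L\Lambda}\ovt B(\cE)$. The positive operator
$b=(\tau\otimes\mathrm{id})(f)$ commutes with $\Lambda$, so it belongs to
$M^{\rm op}$. Also $\sum_{k\in G/\Gamma'}kbk^{-1}\le1$. The set $G/\Gamma'$ is
infinite, since $\Gamma'\cap W=\{1\}$. Taking the trace gives $b=0$, so $f=0$.
Finally, every $x\in\cP_1$ dominates some $g[S]$ with $S\subset Y$ a non-edge, so
$f(x)\le f=0$.
\end{proof}

Let $\cQ_1$ be the set of classes $[\Sigma]$, where $\Sigma\le\Lambda$ has
nonamenable centralizer and $e(x\prec\Sigma)\ne0$ for some $x\in\cP_1$. Let $\cQ$
be the set of finite meets of elements of $\cQ_1$. Both sets are
$\Lambda$-invariant.

\begin{proposition}\label{magic}
We have
\[
\sum_{\xi\in\cQ}p(\xi,x)=1\quad(x\in\cP),\qquad
\sum_{x\in\cP}p(\xi,x)=1\quad(\xi\in\cQ).
\]
\end{proposition}

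\begin{proof}
The terms of each sum are orthogonal by (M1).

\emph{Step 1: for $x\in\cP_1$ there is $\xi\in\cQ_1$ with $e(x\prec\xi)\ne0$.}
Write $x=[K]$ with $K=G\cap gW_{A^\perp}g^{-1}$. This group is icc, and it
commutes with the nonamenable icc group $G\cap gW_Ag^{-1}$. Apply
Proposition \ref{locate} to $\cD$, with $\Pi=\Lambda$. In view of
Lemma \ref{exclude}, it gives a subgroup $K'$ of the same form as $K$ with
$e_\cD(K\prec\Lambda\times K')\ne0$.

We translate this into the language of Theorem \ref{dhi}. The projection $p_0$ is
unitarily equivalent to a projection in the II$_1$ factor $M_n(LK)$. This gives a
subfactor $P_K=(LK)^t\subset L\Lambda$, whose relative commutant is isomorphic to
$(LK)'\cap M$. Tensoring an $L\Lambda$-module with $\cE$ turns its
$P_K$-submodules bijectively into $LK$-submodules and preserves finiteness of
dimension. The same holds for $K'$. The unitary
$\delta_r\otimes\delta_s\mapsto\delta_r\otimes\delta_{rs}$ shows that $\cD$ is
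obtained from
\[
{}_{\Delta(L\Lambda)}\,\ell^2(\Lambda\times\Lambda)\,{}_{L\Lambda\ovt L\Lambda}
\]
by tensoring with $\overline\cE$ on the left and with $\cE$ on the second right
leg. So $\Delta(P_K)\prec L\Lambda\ovt P_{K'}$.

The relative commutant of $P_{K'}$ contains a nonamenable subfactor, so it does
not intertwine into an amenable algebra. Therefore one of the groups $\Sigma_k$ in
Theorem \ref{dhi} has nonamenable centralizer. The relation $P_K\prec L\Sigma_k$
says that $e(K\prec\Sigma_k)\ne0$.

\emph{Step 2: for $\xi\in\cQ_1$ we have}
\begin{equation}\label{sup}
\bigvee_{y\in\cP_1}e(\xi\prec y)=1.
\end{equation}
Write $\xi=[\Sigma]$ with $C=C_\Lambda(\Sigma)$ nonamenable. By \eqref{aug} and
Lemma \ref{exclude}, $e(\Sigma\prec G\cap g\Gamma g^{-1})=0$ for all $g\in\Gt$.
The supremum in \eqref{sup} commutes with $\Sigma C\times G$. If its kernel were
nonzero, it would be admissible over $G$ with $\Pi$ trivial, and would contradict
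Proposition \ref{locate}.

\emph{Step 3: the sums for $\cP_1$ and $\cQ_1$.}
Let $x\in\cP_1$ and $\xi\in\cQ_1$. By Lemmas \ref{trans} and \ref{comb}(a),
$e(x\prec\xi)$ is orthogonal to $e(\xi\prec y)$ for all
$y\in\cP_1\setminus\{x\}$. So $e(x\prec\xi)-p(\xi,x)$ is orthogonal to every term
of \eqref{sup}, and
\begin{equation}\label{onesided}
e(x\prec\xi)=p(\xi,x).
\end{equation}
By Step 1, the projection $\sum_{\xi\in\cQ_1}p(\xi,x)$ is nonzero. It commutes
with $\Lambda$, so it lies in $M^{\rm op}$. If $x=g[A^\perp]$, it also commutes
with $G\cap gW_{\widehat A}g^{-1}$. By Lemma \ref{comb}(d), it equals $1$.

Suppose that $\xi\le\eta$ in $\cQ_1$. By \eqref{onesided},
$0\ne p(\xi,x)\le p(\eta,x)$ for some $x\in\cP_1$, so $\xi=\eta$. By
Lemma \ref{trans}, it follows that $e(\xi\prec x)$ is orthogonal to $p(\eta,x)$
for all $x\in\cP_1$ and all distinct $\xi,\eta\in\cQ_1$. Since
$\sum_\eta p(\eta,x)=1$, we get $e(\xi\prec x)=p(\xi,x)$. Now \eqref{sup} gives
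$\sum_{x\in\cP_1}p(\xi,x)=1$.

\emph{Step 4: meets.}
Suppose that the first formula holds for $x$ and $y$. Then the ranges of the
operators $p(\xi,x)p(\eta,y)$, for $\xi,\eta\in\cQ$, span a dense subspace of
$\cE$. By (M3), the formula holds for $x\wedge y$. The second formula passes to
meets in the same way.
\end{proof}

\section{Commutativity}

We call $(p(\xi,x))_{\xi\in\cQ}$ the \emph{column} of $x\in\cP$, and
$(p(\xi,x))_{x\in\cP}$ the \emph{row} of $\xi\in\cQ$. The next lemma uses only
(M1)--(M3) and Proposition \ref{magic}. It therefore also holds with the roles of
$\cP$ and $\cQ$ exchanged.

\begin{lemma}\label{poset}\leavevmode
\begin{enumerate}
\item[(a)] A projection below $p(\xi,x)$ and $p(\eta,y)$ is below
$p(\xi\wedge\eta,x\wedge y)$. If the columns of $x$ and $y$ commute, the column of
$x\wedge y$ lies in the von Neumann algebra they generate.
\item[(b)] Let $r\ne0$ be a projection below $p(\xi,x)$ and below $p(\xi_i,x_i)$
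for all $i$. If $x$ is the least upper bound of the $x_i$ in $\cP$, then $\xi$ is
the least upper bound of the $\xi_i$ in $\cQ$.
\item[(c)] Suppose that exactly two elements $y_1,y_2\in\cP$ lie strictly between
$x_0$ and $x_1$, where $x_0<x_1$. Then the columns of $y_1$ and $y_2$ commute. If
$p(\xi_0,x_0)p(\xi_1,x_1)\ne0$, then exactly two elements of $\cQ$ lie strictly
between $\xi_0$ and $\xi_1$.
\end{enumerate}
\end{lemma}

\begin{proof}
(a) The first assertion follows from (M3). For the second, the products
$p(\xi,x)p(\eta,y)$ form a partition of unity that refines the column of
$x\wedge y$.

(b) By (M1), $\xi$ is an upper bound. Let $\eta$ be another one, and choose $y$
with $rp(\eta,y)\ne0$. By (M1), $y\ge x_i$ for all $i$. So $y\ge x$, and (M1)
gives $\eta\ge\xi$.

(c) By (M2), the products $r=p(\xi_0,x_0)p(\xi_1,x_1)$ form a partition of unity
that commutes with both columns. Fix $r\ne0$ and put
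$J=\{\eta\in\cQ:\xi_0<\eta<\xi_1\}$. By (M1), if $rp(\eta,y)\ne0$, then
$\eta\in J$ exactly when $y\in\{y_1,y_2\}$. Hence
\[
rp(\eta,y_1)+rp(\eta,y_2)=r\quad(\eta\in J),\qquad
\sum_{\eta\in J}rp(\eta,y_i)=r\quad(i=1,2).
\]
Summing in two ways gives $|J|=2$. For every $\eta\in\cQ$, the projection
$rp(\eta,y_1)$ is either $0$ or $r-rp(\eta,y_2)$, so it commutes with the column
of $y_2$. Now sum over $r$.
\end{proof}

Let $\cF$ be the set of subsets of $Y$ with at most $7$ elements.

\begin{proposition}\label{commute}
The columns of the classes $[S]$, $S\in\cF$, commute. If
$\prod_{S\in\cF}p(\xi_S,[S])\ne0$, then the rows of the classes $\xi_S$ commute.
\end{proposition}

\begin{proof}
Let $S,S'\in\cF$. By (G2) they lie in a set $U\subset Y$ with $4\le|U|\le17$ whose
induced graph has at least three isolated vertices. The classes of all subsets of
$U$ belong to $\cP$ by Lemma \ref{comb}(b).

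Let $a\ne b$ in $U$, and put $T=U\setminus\{a,b\}$. Then $|T|\ge2$ and $T$
contains an isolated vertex of $U$. So every set between $T$ and $U$ is cone-free,
and $T^\perp\cap U=\emptyset$. Suppose that $[T]\le y\le[U]$ in $\cP$. By (P2),
$y=h[D]$ with $h\in W_U$ and $D\subset U$. By (P3), $h^{-1}W_Th\subset W_D$. By
(P1) in $W_U$, we get $T\subset D$ and $h\in W_D$. Thus exactly two elements lie
strictly between $[T]$ and $[U]$, namely $[U\setminus a]$ and $[U\setminus b]$.

By Lemma \ref{poset}(c) and (M2), the columns of $[U]$ and of all the
$[U\setminus a]$ commute. By Lemma \ref{poset}(a), the abelian algebra they
generate contains the column of every subset of $U$. This proves the first
assertion.

For the second, choose $(\eta_D)_{D\subset U}$ with $\eta_S=\xi_S$,
$\eta_{S'}=\xi_{S'}$ and $\prod_Dp(\eta_D,[D])\ne0$. By (M1) and
Lemma \ref{poset}(c), the two elements strictly between
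$\eta_{U\setminus\{a,b\}}$ and $\eta_U$ are $\eta_{U\setminus a}$ and
$\eta_{U\setminus b}$. By Lemma \ref{poset}(a),
$\eta_{D\cap D'}=\eta_D\wedge\eta_{D'}$. The preceding paragraph now applies to
the rows.
\end{proof}

The group $g^{-1}Gg$, for $g\in\Gt$, satisfies the same hypothesis as $G$. So every
statement about the classes $[S]$ also holds for the classes $g[S]$. Let $\cA_g$ be
the von Neumann algebra generated by the columns of the $g[S]$, $S\in\cF$. It is
abelian and atomic, and its atoms are the nonzero products
$\prod_Sp(\xi_S,g[S])$. It is normalized by $\Lambda$, and
$k\cA_gk^{-1}=\cA_{kg}$ for $k\in G$.

\begin{proposition}\label{gamma}
$\cA_{g\gamma}=\cA_g$ for all $g\in\Gt$ and $\gamma\in\Gamma$.
\end{proposition}

\begin{proof}
Since $E$ is symmetric and generates $\Gamma$, it suffices by translation to show
that $\cA_\gamma\subset\cA_1$ for $\gamma\in E$. Let $q=\prod_Sp(\xi_S,[S])$ be an
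atom of $\cA_1$, and let $A\subset Y$ be a seed. The stabilizer of $[A]$ in $G$ is
$G\cap W_{\widehat A}$. Let $\Theta_A$ be the stabilizer of $\xi_A$ in $\Lambda$.
By (M1) and Lemma \ref{calc}(c), applied on both sides,
\[
q\le p(\xi_A,[A])\le p([\Theta_A],[\widehat A]).
\]
For $S\in\cF$, the set $\gamma S$ is an intersection of such sets $\widehat A$ by
Lemma \ref{comb}(b). By (M3), $q$ lies below an entry of the column of
$[\gamma S]$. So the atoms of $\cA_1$ refine those of $\cA_\gamma$.
\end{proof}

\begin{proposition}\label{panel}
Let $q=\prod_{S\in\cF}p(\xi_S,[S])$ be an atom of $\cA_1$, and let $v\in Y$. Put
\[
q^v=\prod_{S\in\cF,\ v\in S}p(\xi_S,[S]),\qquad
q_h=\prod_{S\in\cF}p(\xi_S,h[S])\quad(h\in W_v).
\]
Then $q^v=\sum_{h\in W_v}q_h$.
\end{proposition}

\begin{proof}
The rows of the $\xi_S$ commute. So $q^v$ is the sum of the projections
$r=\prod_Sp(\xi_S,x_S)$ over all families $(x_S)_{S\in\cF}$ in $\cP$ with
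$x_S=[S]$ whenever $v\in S$. The families $(h[S])_S$, for $h\in W_v$, are of this
kind, and they are distinct by Lemma \ref{comb}(c) with $B=\emptyset$. We fix a
family with $r\ne0$ and show that it is one of them.

Applying (M1) and Lemma \ref{poset}(a) to both $q$ and $r$, we get
\begin{equation}\label{order}
x_S\le x_{S'}\iff[S]\le[S'],\qquad x_{S\cap S'}=x_S\wedge x_{S'}.
\end{equation}
Call $T\subset Y\setminus v$ \emph{good} if $|T|\le6$ and at least three vertices
of $T$ are isolated in $T\cup v$.

\emph{Step 1: if $T$ is good, then $x_T=h_T[T]$ with $h_T\in W_{T\cup v}$.}
Put $U=T\cup v$. Both $T$ and $U$ are cone-free. By \eqref{order}, $x_T<[U]$. So
$x_T=h[D]$ with $h\in W_U$ and $D\subsetneq U$, and it suffices to show that
$T\subset D$.

Suppose that $a\in T\setminus D$. By \eqref{order},
$x_T\not\le x_{U\setminus a}=[U\setminus a]$. Hence $h\notin W_{U\setminus a}$,
while
\[
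x_{T\setminus a}=x_T\wedge[U\setminus a]\le h[U\setminus a]\wedge[U\setminus a].
\]
By the splitting \eqref{split1} at $a$, the class $x_{T\setminus a}$ is below a
conjugate of $[R]$, where $R=\{a\}^\perp\cap U$. Either $R$ is empty, or $a$ is not
isolated and $R$ omits $a$ and three isolated vertices. In both cases
$|R|\le|T|-3$. A strictly increasing chain of parabolic classes below a conjugate
of $[R]$ has nested parabolic representatives inside that conjugate of $W_R$. So
it has at most $|R|+1\le|T|-2$ terms.

On the other hand, start with an isolated vertex in $T\setminus a$ and add the
other vertices of $T\setminus a$ one at a time. By (P3) and \eqref{order}, this
gives a strictly increasing chain with $|T|-1$ terms that ends at
$x_{T\setminus a}$. This is a contradiction.

\emph{Step 2: there is $h\in W_v$ with $x_T=h[T]$ for all good $T$.}
Let $T\subset T'$ be good, and put $k=h_{T'}^{-1}h_T\in W_{T'\cup v}$. By
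\eqref{order} and (P3), $kW_Tk^{-1}\subset W_{T'}$. Since $v\notin T^\perp$,
property (P1) in $W_{T'\cup v}$ gives $k\in W_{T'}$. Hence
$h_TW_{Y\setminus v}=h_{T'}W_{Y\setminus v}$.

Every good set contains a good triple. For good triples $I,I'$, condition (G2)
gives a good triple $I''$, disjoint from both, such that $I\cup I''$ and
$I'\cup I''$ are good. So the coset $h_TW_{Y\setminus v}$ is the same for all good
$T$. In particular $h_I\in h_{I''}W_{Y\setminus v}$. Applying the retraction onto
$W_{I\cup v}$ gives $h_I\in W_vW_I$. Thus the common coset is $hW_{Y\setminus v}$
for some $h\in W_v$. For every good $T$ we now have
\[
h^{-1}h_T\in W_{T\cup v}\cap W_{Y\setminus v}=W_T.
\]

\emph{Step 3: $x_S=h[S]$ for all $S\in\cF$.}
This is clear if $v\in S$. If $v\notin S$ and $|S|\le2$, choose a good
$T\supset S$. Then $x_S=x_T\wedge x_{S\cup v}=h[S]$.

In general, $[S]$ is the least upper bound in $\cP$ of the classes $[S']$ with
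$S'\subset S$ and $|S'|\le2$. Indeed, by (P2) and (P3), a parabolic subgroup whose
class is an upper bound contains $W_{S'}$ for each non-edge $S'\subset S$, and
contains each infinite $W_a$ with $a\in S$. These groups generate a finite index
subgroup of $W_S$. Now apply Lemma \ref{poset}(b) to $q$, and then its symmetric
version to $r$. We find that $x_S$ is the least upper bound of the classes
$x_{S'}=h[S']$, and this least upper bound is $h[S]$.
\end{proof}

\section{Proofs of the main results}

Put $\cA=\cA_1$, fix an atom $q\in\cA$, and let $\cK=q\cE$. By
Lemma \ref{comb}(c) and (M1), $\cK u_g$ is orthogonal to $\cK$ for all
$g\in G\setminus\{1\}$. So for $\alpha,\beta\in\cK$, all Fourier coefficients of
$\alpha^*\beta\in L^1(M)$ vanish except the one at the identity. That is,
\[
\alpha^*\beta=\langle\beta,\alpha\rangle1.
\]
An orthonormal basis of $\cK$ therefore consists of bounded vectors
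$w_1,\dots,w_d$ with $w_i^*w_j=\delta_{ij}1$; in particular $d\le t$. The
projection onto the $G$-span of $\cK$ is
\[
z=\sum_{i=1}^dw_iw_i^*\in L\Lambda.
\]
Every bounded vector $\alpha$ equals $(\alpha w_1^*)w_1$. So the $\Lambda$-span of
$\cK$ is $\cE$, and $\Lambda$ acts transitively on the atoms of $\cA$.

Call a subgroup $J\le G$ \emph{compatible} if the projection onto the $J$-span of
$\cK$ belongs to $\cA$, and each of its $\Lambda$-conjugates is equal or
orthogonal to it. Let $\Lambda(J)\le\Lambda$ be the stabilizer of this projection.
By transitivity,
\begin{equation}\label{spans}
\text{the $J$-span of $\cK$ equals the $\Lambda(J)$-span of $\cK$.}
\end{equation}
Every subgroup $J$ that normalizes $\cA$ is compatible, because $\Lambda$ permutes
the $J$-orbits of atoms.

\begin{lemma}\label{finish}
If $G$ is generated by compatible subgroups, then $t=1$ and $\cK=\C w$ for a
unitary $w$. The atoms of $\cA$ are then the projections onto the lines
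$\C\lambda_sw$, $s\in\Lambda$.
\end{lemma}

\begin{proof}
Let $\Lambda_0$ be the stabilizer of $q$. Let $\Lambda'$ be generated by
$\Lambda_0$ and the groups $\Lambda(J)$. By \eqref{spans}, the $\Lambda'$-span of
$\cK$ is $G$-invariant and the $G$-span of $\cK$ is $\Lambda'$-invariant. So both
equal $z\cE$.

Thus $z$ commutes with $\Lambda'$. The projections $\lambda_sz\lambda_s^*$, for
$s\in\Lambda/\Lambda'$, are sums over disjoint sets of atoms, so they are
orthogonal. They have the same positive trace, so $\Lambda'$ has finite index.
Since $\Lambda$ is icc, $z=1$. In particular $t=d$.

If $s\notin\Lambda_0$, then $\lambda_s\cK$ is orthogonal to $\cK$. Hence the matrix
units $w_iw_j^*$ belong to $L\Lambda_0$. If $s\in\Lambda_0$, then
$\lambda_s=\sum_i(\lambda_sw_i)w_i^*$ lies in their span. So
$L\Lambda_0\cong M_d(\C)$. Then $\Lambda_0$ is finite, and its trivial
representation forces $d=1$.
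\end{proof}

Once $t=1$, we take $n=1$ and $p_0=1$, so that $w$ is a unitary in $L\Lambda=M$.
By Lemma \ref{finish},
\begin{equation}\label{grouplike}
wu_gw^*\in\T\{\lambda_s:s\in\Lambda\}
\quad\text{whenever $g\in G$ normalizes }\cA.
\end{equation}

\begin{proof}[Proof of Theorem \ref{B}]
Let $v\in Y$ and write $W_v=\{1,h\}$. In Proposition \ref{panel}, both $q^v$ and
$q_h$ belong to $\cA_h$. Hence so does $q=q^v-q_h$. This holds for every atom, so
$\cA_1\subset\cA_h$. By translation $\cA_g\subset\cA_{gh}$ for all $g\in\Gt$, with
equality because $h^2=1$. Together with Proposition \ref{gamma}, this shows that
all the algebras $\cA_g$ coincide.

So $G$ normalizes $\cA$, and Lemma \ref{finish} applies. By \eqref{grouplike},
$wu_gw^*=\omega(g)\lambda_{\delta(g)}$ for a character $\omega$ and an injective
homomorphism $\delta:G\to\Lambda$. These unitaries generate $L\Lambda$, so $\delta$
is onto.
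\end{proof}

\begin{proof}[Proof of Theorem \ref{A}]
By Proposition \ref{gamma}, $\Gamma_0$ normalizes $\cA$, so it is compatible. Let
$v=\gamma a$ with $\gamma\in\Gamma$ and $a\in Y$. View $q$ as an atom
$\prod_Sp(\xi_S,[\gamma S])$ of $\cA_\gamma=\cA$. Since $W_v\subset G$, the
translate of Proposition \ref{panel} says that the projection onto the $W_v$-span
of $\cK$ is $\prod_{S\ni a}p(\xi_S,[\gamma S])$. This projection belongs to $\cA$.
By (M1), each of its $\Lambda$-conjugates is equal or orthogonal to it. So $W_v$ is
compatible, and Lemma \ref{finish} applies.

Put $\Lambda_v=\Lambda(W_v)$. By \eqref{spans},
$w\,\ell^2(W_v)=\ell^2(\Lambda_v)\,w$, that is, $wL(W_v)w^*=L\Lambda_v$. Formula
\eqref{grouplike} gives $\delta$ and $\omega$. It follows that $\Lambda_v$ and
$\Lambda_{v'}$ commute for adjacent $v,v'$, and that $\delta(\gamma)$ conjugates
$\Lambda_v$ onto $\Lambda_{\gamma v}$. We obtain a homomorphism from the asserted
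semidirect product to $\Lambda$. It is onto because its image generates $L\Lambda$.

A nontrivial element of the semidirect product has the form $s_1\cdots s_m\gamma$,
where $s_1\cdots s_m$ is a reduced word with $s_i\in\Lambda_{v_i}\setminus\{1\}$,
and $m\ge1$ or $\gamma\ne1$. Each $w^*\lambda_{s_i}w\in L(W_{v_i})$ has trace zero.
So $w^*\lambda_{s_1\cdots s_m\delta(\gamma)}w$ is supported on elements
$h_1\cdots h_m\gamma$ with $h_i\in W_{v_i}\setminus\{1\}$. These elements are
nontrivial, since being reduced depends only on the sequence $(v_i)$. Hence
$\lambda_{s_1\cdots s_m\delta(\gamma)}$ has trace zero, and the homomorphism is
injective.

If $W_v$ is cyclic of square-free order $n$, then $L\Lambda_v\cong\C^n$. So
$\Lambda_v$ is abelian of order $n$, hence cyclic. Choosing isomorphisms
$\Lambda_v\cong W_v$ at representatives of the $\Gamma_0$-orbits, which are free,
gives $\Lambda\cong G$. If $n=2,3$, every permutation of the dual group
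$\Z/n\Z$ is affine. So $\operatorname{Ad}w$ maps the canonical unitaries of $W_v$
to scalar multiples of those of $\Lambda_v$. If this holds for all $v$, then every
$wu_gw^*$ is a scalar multiple of some $\lambda_s$, and $G$ is strongly
W$^*$-superrigid.
\end{proof}

\begin{proof}[Proof of Corollary \ref{C}]
(1) If $\Gamma_0$ is finitely generated, put $\Gamma=\Gamma_0$. Otherwise embed
$\Gamma_0$ in a finitely generated group $\Gamma$, using the
Higman--Neumann--Neumann theorem. Choose a generic $X$ by Lemma \ref{exist}, and
let $W$ be its right-angled Coxeter group. Let $W^0$ be the kernel of the map
$W\to(\Z/2\Z)^Y$ that sends the generator at $\gamma a$ to the basis vector at $a$.
This subgroup is $\Gamma$-invariant and has finite index. It is torsion-free:
every torsion element of $W$ is conjugate into $W_T$ for a clique $T$, and by (G1)
a clique meets each orbit at most once.

By Theorem \ref{B}, $G=W^0\rtimes\Gamma_0$ is strongly W$^*$-superrigid. It
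retracts onto $\Gamma_0$, and it is torsion-free if $\Gamma_0$ is. By
\eqref{split1} and induction, $W_T$ is of type $F_\infty$ for finite $T$. By
\eqref{split2} and induction on the number of orbits, $W\rtimes\Gamma$ is of type
$F_k$ whenever $\Gamma$ is. This includes finite generation ($k=1$) and finite
presentability ($k=2$). When $\Gamma=\Gamma_0$, the group $G$ has finite index in
$W\rtimes\Gamma$ and inherits these properties.

(2) Apply Lemma \ref{exist} and Theorem \ref{B} with $\Gamma$ trivial.

(3) Apply Theorem \ref{A} with $\Gamma$ trivial and $H_a=\Z$. The groups
$\Lambda_v$ are infinite abelian because $L\Lambda_v\cong L\Z$. Conversely, the von
Neumann algebra of an infinite abelian group admits a trace preserving isomorphism
with $L\Z$, and such isomorphisms of vertex algebras extend to graph products
\cite{CF}.
\end{proof}

\end{document}
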